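\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\G}{\mathsf G}
\DeclareMathOperator*{\E}{\mathbb E}
\newcommand{\step}[2]{\medskip\noindent\textit{\textbf{Step #1:} #2}}

\begin{document}
\title{The Wiener--Wintner Theorem Along Polynomials and Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,\nu,T)$ be a measure-preserving system and $f\in L^p(X)$, $p>1$. We show that for almost every $x$ the averages
\[
\frac1N\sum_{n\le N}e^{2\pi i R(p_n)}f(T^{P(p_n)}x)
\]
converge for \emph{all} integer polynomials $P$ and \emph{all} real polynomials $R$, where $p_n$ is the $n$th prime. The same holds with $n$ in place of $p_n$. In particular, the Wiener--Wintner Theorem holds along the squares. When $P(t)=t$, the polynomial phases can be replaced by arbitrary nilsequences.
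\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(X,\nu,T)$ be a measure-preserving system, that is, a probability space with a measure-preserving map $T$. Put $e(t)=e^{2\pi it}$. Wiener and Wintner \cite{WW} found that Birkhoff's Theorem survives modulation, with one null set serving all frequencies.

\begin{theorem}[Wiener--Wintner]
If $f\in L^1(X)$, then for almost every $x$ the averages $\frac1N\sum_{n\le N}e(n\theta)f(T^nx)$ converge for all $\theta\in\R$.
\end{theorem}

Fornal, Fragkos, Krause, Lacey, Mousavi and Sun \cite{FFKLMS} proved the analogue in which $n$ runs over the primes $p_1<p_2<\cdots$. We extend their theorem to polynomial times and polynomial phases. We take $T$ to be invertible. By passing to the natural extension of the process $(f(T^nx))_n$, the results hold for non-invertible $T$ whenever $P(\mathbb N)\subset\mathbb N$.

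\begin{theorem}\label{t:main}
Let $a_n=n$ or $a_n=p_n$, and let $f\in L^p(X)$, $1<p\le\infty$. There is a set $X_f$ of full measure such that for all $x\in X_f$,
\[
\lim_{N\to\infty}\frac1N\sum_{n\le N}\phi(R(a_n))\,f(T^{P(a_n)}x)
\]
exists for all nonconstant $P\in\Z[t]$, all $R\in\R[t]$, and all continuous $1$-periodic $\phi$.
\end{theorem}

A \emph{nilsequence} is a sequence $F(g(n)\Gamma)$, where $G/\Gamma$ is a nilmanifold, $g$ is a polynomial sequence in $G$, and $F$ is continuous.

\begin{theorem}\label{t:nil}
Let $f\in L^p(X)$, $1<p\le\infty$. For almost every $x$, the averages $\frac1N\sum_{n\le N}\psi(p_n)f(T^{p_n}x)$ converge for all nilsequences $\psi$.
\end{theorem}

Both theorems fail for $p=1$, even without weights \cite{BM,LaV}. Both come from a uniform statement, in which $\mathcal Z_k$ is the Host--Kra factor of order $k$ and $\Lambda$ is the von Mangoldt function.

\begin{theorem}\label{t:uniform}
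Let $T$ be ergodic, let $k\ge1$, and let $f\in L^\infty(X)$ be orthogonal to $\mathcal Z_k$. Let $P\in\Z[t]$ have degree $d\ge1$, and let $\lambda=1$ or $\lambda=\Lambda$. Then for almost every $x$,
\[
\lim_{N\to\infty}\ \sup_{\deg R<(k+1)d}\Bigl|\frac1N\sum_{n\le N}\lambda(n)e(R(n))f(T^{P(n)}x)\Bigr|=0 .
\]
If $P(t)=t$, the phases $e(R)$ may be replaced by the class $\mathcal F$ of all sequences $F(g(n)\Gamma)$, where the degree $k$ filtered nilmanifold $G/\Gamma$ and the smooth function $F$ are fixed and $g$ varies.
\end{theorem}

The bound on $\deg R$ is optimal. A skew product on $\mathbb T^{k+1}$ has a character orthogonal to $\mathcal Z_k$ whose orbits are polynomial phases of degree $k+1$.

\medskip
For $a_n=n$ and $P(t)=t$ these results are due to Lesigne \cite{Les}, Frantzikinakis \cite{Fr}, Host and Kra \cite{HK2}, and Eisner and Zorin-Kranich \cite{EZK}. For $R=0$ they are due to Bourgain \cite{B}, Wierdl \cite{Wi} and Nair \cite{Nair}. Along the primes, \cite{FFKLMS} treats linear $P$ and $R$, and Fornal and Krause \cite{FK} have since proved the double recurrence theorem. For nonlinear $P$, the closest work is that of Eisner and Krause \cite{EK}. They treat the weights $e(n\theta)$ with $\theta$ confined to sets of badly approximable numbers of small Minkowski dimension. To our knowledge, Theorem \ref{t:main} is new already for $\frac1N\sum e(n\theta)f(T^{n^2}x)$. We do not obtain general nilsequence weights when $\deg P\ge2$, nor the pointwise return times theorem along $P$.

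\medskip
As in \cite{FFKLMS}, we compare the averages with a periodic model, and split the model into pieces $W_Q$ with denominators of size $Q$. There, a union bound is taken over the roughly $Q$ scales lying below the period of $W_Q$, so the saving at each scale must beat $Q^{-1}$. We avoid this union bound. On each block of length $Q^{O(1)}$ we majorize the supremum over phases by a small trigonometric polynomial with denominators $Q^{O(1)}$. Bourgain's multi-frequency inequality then handles all scales at a cost of $(\log Q)^2$, and any power saving suffices. This is done in \S\ref{s:fixed}, with an estimate for exponential sums on the curves $P(n')-P(n)=h$ proved in the Appendix.

The second difficulty is that the values of $P$ are sparse, so no Gowers norm of a weight controls the comparison with the model. In \S\ref{s:compare} we use the inverse theorem of Leng, Sah and Sawhney \cite{LSS} and Leng's equidistribution theorem \cite{Leng} to show that the extremal phases come from a short list. For each phase on the list, the comparison is ordinary Fourier analysis.

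\subsection{Notation}
We write $[N]=\{1,\dots,N\}$, and $\E$ denotes an average. Fix $P$ and $k$, and put $s=(k+1)d-1$. Replacing $T$ by $T^{-1}$ if necessary, we assume that $P$ has positive leading coefficient. The constants $c,C>0$ and those implied by $\lesssim$ may change from line to line and depend on $P$ and $k$. Bounds containing $\varepsilon$ hold for every $\varepsilon>0$, with constants depending on $\varepsilon$.

The polynomials $t^jP(t)^l$, with $0\le j<d$ and $0\le l\le k$, form a basis for the polynomials of degree at most $s$. So each such polynomial is uniquely
\begin{equation}\label{e:split}
R=S\circ P+\rho,\qquad \deg S\le k,\quad \rho\in\mathcal R:=\operatorname{span}\{t^jP^l: 1\le j<d,\ 0\le l\le k\}.
\end{equation}
If $\rho$ has rational coordinates in this basis, $\operatorname{den}\rho$ is their least common denominator.

The group $\Zh=\prod_p\Z_p$ carries its Haar probability measure, and $e_p$ is the standard character of $\Q_p$, so that $e=\prod_pe_p$ on $\Q$. We write $r\,\|\,q$ if $r\mid q$ and $(r,q/r)=1$. We use two divisor bounds without comment. First, $C^{\#\{p\mid q\}}\lesssim q^\varepsilon$. Second, only $O(Q^\varepsilon)$ integers up to $Q$ are composed of primes dividing a given integer of size $Q^{O(1)}$.

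\subsection{Gowers Norms}
Put $\Delta_h\theta(n)=\theta(n)\overline{\theta(n+h)}$, and let $U^K[N]$ be the usual normalized Gowers norm. Recall that $|\E_{n\in[N]}\theta(n)e(R(n))|\lesssim\|\theta\|_{U^{s+1}[N]}$ when $\deg R\le s$.

\begin{proposition}\label{p:pet}
There is $K=K(P,k)$ with the following property. Let $\mathbb G$ be a cyclic group of prime order comparable to $N^d$, let $f$ be $1$-bounded on $\mathbb G$, let $\theta$ be supported on $[2N]$, and put
\[
\mathcal U=\E_{x\in\mathbb G}\|\theta(\cdot)f(x+P(\cdot))\|_{U^{s+1}[2N]}^{2^{s+1}} .
\]
\begin{enumerate}
\item[(a)] We have $\mathcal U\lesssim\|\theta\|_{U^K[2N]}^{2^{s+1}}$.
\item[(b)] If $|\theta|\le1$, $\mathcal U\ge\delta$ and $N\ge C\delta^{-C}$, then $\|f\|_{U^K(\mathbb G)}\gtrsim\delta^C$.
\end{enumerate}
\end{proposition}

\begin{proof}
With $\mathcal C$ denoting conjugation and $h\in\Z^{s+1}$,
\[
\mathcal U\approx N^{-s-2}\sum_{n,h}\Delta_{h_1}\cdots\Delta_{h_{s+1}}\theta(n)\,A(n,h),\qquad
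A(n,h)=\E_x\prod_{\omega\in\{0,1\}^{s+1}}\mathcal C^{|\omega|}f(x+P(n+\omega\cdot h)).
\]

(a) For $O(1)$ integer polynomials $q_i$ of degree at most $d$ and $1$-bounded $f_i$, we have
\[
\Bigl|\sum_n\theta(n)\E_x\prod_if_i(x+q_i(n))\Bigr|\lesssim N\|\theta\|_{U^{K'}[2N]},
\]
with $K'$ and the constant independent of the coefficients. This is the PET induction of \cite[Lemma 3.5]{FHK}. Each use of Cauchy--Schwarz in $x$ replaces $\theta$ by $\Delta_u\theta$, and the family by one of lower type. This is so for every $u$, so no error term arises. When all the $q_i$ are constant, the left side is at most $|\sum\theta|$. Apply this for each $h$, with the weight $\Delta_{h_1}\cdots\Delta_{h_{s+1}}\theta$, and use H\"older's inequality.

(b) We use the following case of a theorem of Kravitz, Kuca and Leng \cite[Theorem 1.6]{KKL}. Let the $q_i$ have degree $d$, distinct leading coefficients of size $O(1)$, and arbitrary lower coefficients. If $|\E_x\E_{t\in[N]}\prod_if_i(x+q_i(t))|\ge\delta$, then $\|f_1\|_{U^{K'}(\mathbb G)}\gtrsim\delta^C$. To get this form, apply their theorem to the periodic extensions of the $f_i$, cut off to a sufficiently long interval. The resulting box norm has differences in bounded nonzero multiples of $[-N^d,N^d]$. These have bounded density on $\mathbb G$, so by Cauchy--Schwarz the box norm is controlled by a Gowers norm.

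Now $|A|^2$ has mean $\gtrsim\delta^2$ on a box of side $O(N)$. Hence it has mean $\gtrsim\delta^2$ on some segment $(n_0,h_0)+t(1,1,2,4,\dots,2^s)$, $t\in[N]$. On this segment the polynomials $P(n+\omega\cdot h)$ have distinct bounded leading coefficients in $t$. Also, $|A|^2$ is the average over $u\in\mathbb G$ of the expression $A$ formed with $\Delta_uf$ in place of $f$. So $\|\Delta_uf\|_{U^{K'}}\gtrsim\delta^C$ for a proportion $\gtrsim\delta^2$ of the $u$, which gives (b).
\end{proof}

\section{The Periodic Model, with Fixed Complexity}\label{s:fixed}

For $z\ge1$ let
\[
\lambda_z(n)=\prod_{p\le z}(1-1/p)^{-1}\mathbf 1_{p\nmid n}
\]
be the Cram\'er model, so that $\lambda_1=1$. It is a probability density on $\Zh$, with local factors $\lambda_{z,p}$. For rational $\rho\in\mathcal R$ and $Q$ a power of $2$, define
\[
\G(\xi)=\int_{\Zh}e(\rho(n)-\xi P(n))\lambda_z(n)\,dn,\qquad
w_q(m)=\sum_{(a,q)=1}\G(a/q)e(am/q),\qquad W_Q=\sum_{Q/2<q\le Q}w_q .
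\]
These depend on $\rho$ and $z$, and $|W_Q|\le Q^2$. When $P(t)=t$ and $z\ge Q$, $W_Q$ is the piece $\Lambda_Q$ of the Heath-Brown model used in \cite{FFKLMS}. For $f\colon\Z\to\mathbb C$ put
\[
B_{Q,H,Y}f(x)=\E_{m\in[Y]}\ \sup_{S,\rho,z}\Bigl|\E_{t\in[H]}W_Q(m+t)e(S(t))f(x+m+t)\Bigr|,
\]
where $S$ runs over the real polynomials of degree at most $k$. For a function on $X$, read $f(T^{m+t}x)$ in place of $f(x+m+t)$. The goal of this section is the following maximal estimate.

\begin{proposition}\label{p:max}
There are $c,C_0,C>0$ such that, with $H=Q^{C_0}$, every $1$-bounded $f$ on $X$ satisfies
\[
\Bigl\|\sup_{Y\ge Q^C}B_{Q,H,Y}f\Bigr\|_{L^2(X)}\lesssim Q^{-c}.
\]
\end{proposition}

It follows from a statement about a single block.

\begin{lemma}\label{l:major}
Let $C_0$ be a large integer, let $I$ be an interval of length $H=Q^{C_0}$, and let $f$ be $1$-bounded on $I$. There is a trigonometric polynomial $\mathcal M\ge0$ on $\Zh$, with frequencies of denominator at most $Q^C$, such that $\|\mathcal M\|_{L^2(\Zh)}\lesssim Q^{-c}$ and
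\[
\sup_{S,\rho,z}\Bigl|\E_{y\in I}W_Q(y-x)e(S(y))f(y)\Bigr|\le\mathcal M(x)\qquad\text{for all }x\in\Z.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:max} assuming Lemma \ref{l:major}]
Fix a Schwartz function $\varphi\ge\mathbf 1_{[0,1]}$ with $\widehat\varphi$ compactly supported. Bourgain's multi-frequency inequality \cite[\S4]{B} says that if $\Xi\subset\mathbb T$ is $\sigma$-separated, then
\[
\Bigl\|\sup_{Y\ge C/\sigma\text{ dyadic}}\Bigl|\sum_{\xi\in\Xi}e(\xi x)\sum_m\frac{\varphi(m/Y)}Yc_\xi(x+m)\Bigr|\Bigr\|_{\ell^2_x}
\lesssim\log^2(2+|\Xi|)\Bigl(\sum_\xi\|c_\xi\|_{\ell^2}^2\Bigr)^{1/2}.
\]
(Apply the usual form to $\sum e(\xi x)c_\xi(x)$, after restricting each $\widehat{c_\xi}$ to $|\theta|<\sigma/2$.)

Let $f$ be $1$-bounded on $\Z$ and let $Z$ be large. For $y\in[2Z]$, let $\mathcal M_y(x)=\sum_\xi c_\xi(y)e(\xi x)$ be the majorant for the block $y+[H]$. For other $y$ put $\mathcal M_y=0$. If $x,Y\in[Z]$, then
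\[
B_{Q,H,Y}f(x)\le\E_{m\in[Y]}\mathcal M_{x+m}(x).
\]
Since $\mathcal M_y\ge0$, we may replace this average by the smooth average at the next dyadic scale. Here $|\Xi|$ and $1/\sigma$ are $Q^{O(1)}$, and
\[
\sum_\xi\|c_\xi\|_{\ell^2}^2=\sum_y\|\mathcal M_y\|_2^2\lesssim ZQ^{-2c}.
\]
Thus the supremum over $Q^C\le Y\le Z$ has mean square $O(Q^{-c})$ on $[Z]$. Apply this to the sequences $f(T^nx)$, integrate over $X$, and let $Z\to\infty$.
\end{proof}

The rest of the section proves Lemma \ref{l:major}. We may assume that $Q$ is large. We begin with a moment inequality of a familiar kind; compare \cite{GLZ,Tao,KLLM}.

\begin{lemma}\label{l:moment}
Let $\Phi=\sum_{q\le Q}\Phi_q$, where $\Phi_q$ is spanned by the $e(ax/q)$ with $(a,q)=1$. Suppose that for every $r$ and every $x$,
\[
\sum_{q:\ r\|q}\E\bigl[\,|\Phi_q|^2\bigm|x\bmod r\bigr]\le V .
\]
Then $\|\Phi\|_{L^{2n}(\Zh)}\lesssim_{n,\varepsilon}Q^\varepsilon V^{1/2}$ for every integer $n\ge1$.
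\end{lemma}

\begin{proof}
Let $x,x'\in\Zh$ be independent. For a set $A$ of primes, let $x^A$ have coordinates $x'_p$ for $p\in A$ and $x_p$ otherwise. Put
\[
\widetilde\Phi_q=\sum_{A\subset\{p\mid q\}}(-1)^{|A|}\Phi_q(x^A).
\]
Since $\Phi_q$ has mean zero in each coordinate $p\mid q$, we have $\E_{x'}\widetilde\Phi_q=\Phi_q(x)$. Exchanging $x_p$ and $x_p'$ changes the sign of $\widetilde\Phi_q$ if $p\mid q$, and has no effect otherwise. So for independent random signs $\epsilon_p$, Jensen's inequality and Bonami's inequality give
\[
\|\Phi\|_{2n}\le\Bigl\|\sum_q\widetilde\Phi_q\prod_{p\mid q}\epsilon_p\Bigr\|_{2n}\lesssim Q^\varepsilon\Bigl\|\sum_q|\widetilde\Phi_q|^2\Bigr\|_n^{1/2}.
\]
Here we used that $O(Q^\varepsilon)$ moduli share each set of prime factors.

Expand the $n$th power as a sum over $q_1,\dots,q_n$. Write $q_n=ru$, where $r$ is composed of primes dividing $q_1\cdots q_{n-1}$ and $u$ is coprime to that product. There are $O(Q^\varepsilon)$ choices of $r$. Only the last factor depends on the coordinates at primes dividing $u$. Integrating these out bounds that factor by
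\[
CQ^\varepsilon\sum_{A\subset\{p\mid r\}}\E\bigl[\,|\Phi_{ru}|^2\bigm|x^A\bmod r\bigr].
\]
The sum of this over $u$ is $O(Q^{2\varepsilon}V)$. Repeat with $q_{n-1},\dots,q_1$.
\end{proof}

Next we factor the model. We have $\G=\prod_p\G_p$, where $\G_p$ is the corresponding integral over $\Z_p$, and $|\G_p|\le1$. Hua's bound \cite[Chapter 1]{Hua} says that $|\int_{\Z_p}e_p(R)|\lesssim p^{-B/s}$ if $\deg R\le s$ and the largest nonconstant coefficient of $R$ has $p$-adic size $p^B$. Applying it also to $R(pn)$ gives the same bound on $\Z_p^\times$. Put $\kappa=1/(2s)$. It follows that for any set $\mathcal P$ of primes,
\begin{equation}\label{e:gauss}
\prod_{p\in\mathcal P}|\G_p(a/q)|\lesssim D^{-\kappa},\qquad D=\text{the $\mathcal P$-part of }\operatorname{lcm}(q,\operatorname{den}\rho).
\end{equation}

For a prime $p$ and $i\ge0$, define on $\Z_p$
\begin{equation}\label{e:u}
u_i(m)=p^i\sum_{\substack{n\in\Z_p:\ P(n)=m\\|P'(n)|_p=p^{-i}}}\lambda_{z,p}(n)e_p(\rho(n)).
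\end{equation}
By a change of variables, $\sum_iu_i$ is the density of the image of $e_p(\rho)\lambda_{z,p}\,dn$ under $P$. Its Fourier coefficients are therefore the $\G_p(\xi)$. We have $|u_i|\lesssim p^i$ and $\sum_i\|u_i\|_1\le1$, and $\|u_i\|_1\lesssim p^{-i/d}$ by \eqref{e:sublevel}.

Let $\Pi_j$ be the projection onto frequencies of exact denominator $p^j$. For $b$ composed of primes dividing $q$, put
\[
v_{q,b}=\prod_{p^j\|q}\Pi_ju_{\operatorname{ord}_pb},\qquad v_q=\sum_bv_{q,b}.
\]
These functions are $q$-periodic, and $w_q=v_q\prod_{p\nmid q}\G_p(0)$. The bounds above and Rankin's trick give
\begin{equation}\label{e:v}
\|v_q\|_1\lesssim q^\varepsilon,\qquad|v_{q,b}|\lesssim q^\varepsilon b,\qquad\sum_{b>K}\|v_{q,b}\|_1\lesssim q^\varepsilon K^{-1/(2d)}.
\end{equation}
A prime on $v$ indicates that it is formed from a second pair $(\rho',z')$.

\begin{lemma}\label{l:corr}
For $q,q',b,b'\le Q$ put
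\[
\mathcal K(x,x')=\sup_{S,\rho,z,\rho',z'}\Bigl|\E_{y\in I}v_{q,b}(y-x)\overline{v'_{q',b'}(y-x')}e(S(y))\Bigr| .
\]
If $q=q'$, then $\E_{x,x'}\mathcal K\lesssim Q^\varepsilon(bb')^Cq^{-c}+Q^{-1}$. In general, $\mathcal K\lesssim Q^\varepsilon(bb')^C\tilde q^{\,-c}+Q^{-1}$, where $\tilde q$ is the largest divisor of $q$ coprime to $q'$.
\end{lemma}

\begin{proof}
Let $F(y)$ be the product of the two $v$'s. Its period and its size are $Q^{O(1)}$. If the average exceeds $Q^{-1}$, then $e(S)$ has correlation at least $Q^{-O(1)}$ with a frequency of $F$. By Weyl's inequality, $S=S_0+S_1$, where $S_0$ is rational with denominator $Q^{O(1)}$ and $|S_1'|\le Q^{O(1)}/H$ on $I$. These exponents do not depend on $C_0$. Splitting $I$ into full periods of $Fe(S_0)$ therefore bounds the average by $|\int_{\Zh}Fe(S_0)|+O(Q^{-1})$, if $C_0$ is large.

This integral is a product over primes. For the first claim, apply \eqref{e:local} at each $p\mid q$; the residues of $x-x'$ at different primes are independent. For the second, apply \eqref{e:local2} at each $p\mid\tilde q$, and the trivial bound at the other primes.
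\end{proof}

We can now control individual moduli. Put
\[
\beta_q(x)=\sup_{S,\rho,z}\Bigl|\E_{y\in I}v_q(y-x)e(S(y))f(y)\Bigr|,
\]
a $q$-periodic function. Given a small $\tau>0$, call $r\le Q$ \emph{heavy} if $\max_x\beta_r(x)>Q^{-2\tau}$. The count of heavy moduli below is a large values argument in the manner of Hal\'asz and Montgomery.

\begin{lemma}\label{l:single}
There are $c_1,C_1>0$, independent of $\tau$, such that $\|\beta_q\|_2\lesssim Q^{-c_1}$ for $Q/2<q\le Q$, and there are $O(Q^{C_1\tau})$ heavy moduli.
\end{lemma}

\begin{proof}
Define $\beta_{q,b}$ like $\beta_q$, with $v_{q,b}$ in place of $v_q$. By \eqref{e:v},
\begin{equation}\label{e:beta}
\beta_q\le\sum_{b\le K}\beta_{q,b}+O(Q^\varepsilon K^{-1/(2d)}).
\end{equation}
Choose nearly extremal parameters for each $x\bmod q$, and apply Cauchy--Schwarz in $y$ to remove $f$. This gives $(\E_x\beta_{q,b})^2\lesssim\E_{x,x'}\mathcal K$, with $q'=q$ and $b'=b$. Taking $K$ to be a small power of $Q$, Lemma \ref{l:corr} yields $\E\beta_q\lesssim Q^{-c}$. Since $\beta_q\lesssim Q^\varepsilon$, the first claim follows.

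Now take $K=Q^{6d\tau}$. By \eqref{e:beta}, for each heavy $r$ there is a function $a_r=v_{r,b}(\cdot-x)e(S)$ with $b\le K$ and
\[
|\E_Ifa_r|\ge\sigma:=Q^{-2\tau}/(2K).
\]
Call two moduli \emph{distant} if one of them has a divisor larger than $U=Q^{C'\tau}$ that is coprime to the other. Given $n$ pairwise distant heavy moduli, Cauchy--Schwarz and Lemma \ref{l:corr} give
\[
(n\sigma)^2\lesssim nQ^{C\tau}+n^2\bigl(Q^{C\tau}U^{-c}+Q^{-1}\bigr).
\]
For $C'$ large and $\tau$ small, the last term is absorbed by the left side, so $n\lesssim Q^{O(\tau)}$. Take a maximal such family. Every heavy modulus fails to be distant from some member, and each member accounts for $O(UQ^\varepsilon)$ moduli.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:major}]
Fix a small $\tau$ with $(C_1+1)\tau\le c_1/2$. Let $\mathcal Q$ be the set of $q\in(Q/2,Q]$ of the form $ru$, with $r$ heavy and $u\le Q^\tau$. These moduli contribute at most $\sum_{q\in\mathcal Q}\beta_q$. This is a trigonometric polynomial with denominators at most $Q$, and its $L^2$ norm is $O(Q^{-c_1/2})$.

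Fix $(S,\rho,z)$ and put $F=e(S)f$. The other moduli contribute
\[
\Phi=\sum_{q\in(Q/2,Q]\setminus\mathcal Q}\Phi_q,\qquad\Phi_q(x)=\E_{y\in I}w_q(y-x)F(y).
\]
If $q=ru$ with $(r,u)=1$, the Chinese Remainder Theorem and orthogonality give
\begin{equation}\label{e:cond}
\E\bigl[\,|\Phi_q|^2\bigm|x\bmod r\bigr]=\sum_{(a,u)=1}\ \prod_{p\nmid r}|\G_p(a/u)|^2\ \Bigl|\E_{y\in I}v_r(y-x)F(y)e(ay/u)\Bigr|^2 .
\end{equation}

Suppose that $r\le Q^{1-\tau}$. Then $u>Q^\tau/2$, and the product is $O(Q^{-2\kappa\tau})$ by \eqref{e:gauss}. Split $I$ into classes modulo $r$, and apply Minkowski's inequality and then the large sieve on each class. As $H\ge Q^3$, the sum of the last factor of \eqref{e:cond} over all $a/u$ is $\lesssim\|v_r\|_1^2\lesssim Q^\varepsilon$.

Suppose that $r>Q^{1-\tau}$. Then $u<Q^\tau$, so $r$ is not heavy. There are at most $Q^{2\tau}$ fractions $a/u$, and each contributes at most $\beta_r(x)^2\le Q^{-4\tau}$.

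So Lemma \ref{l:moment} applies with $V\lesssim Q^{-\kappa\tau}$, and
\begin{equation}\label{e:high}
\|\Phi\|_{4n}\lesssim_nQ^{-\kappa\tau/3}\qquad\text{for every }n.
\end{equation}

It remains to take the supremum. If $\operatorname{den}\rho>Q^{3/\kappa}$, then $|\Phi|\lesssim Q^{-1}$ by \eqref{e:gauss}. Otherwise $\rho$ has $Q^{O(1)}$ values modulo integer polynomials, and we may assume $z\le Q^{3/\kappa}$. The functions $e(S)$ on $I$ have a $Q^{-3}$-net of size $Q^{O(1)}$ in the uniform norm. So, up to an error $O(Q^{-1})$, the supremum is a maximum over $Q^{O(1)}$ functions $\Phi$. With $A=Q^{-\kappa\tau/4}$,
\[
\max_\Phi|\Phi|\le A+A^{1-2n}\sum_\Phi|\Phi|^{2n}.
\]
The right side is a trigonometric polynomial with denominators at most $Q^{2n}$. By \eqref{e:high}, its $L^2$ norm is $O(A)$ once $n$ is a large enough constant. Add to it $\sum_{q\in\mathcal Q}\beta_q+CQ^{-1}$ to obtain $\mathcal M$.
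\end{proof}

\section{The Polynomial Averages and the Periodic Model}\label{s:compare}

Fix $1<\alpha\le2$, on which constants may now depend. For a large integer $N$ put
\[
J=(N,\alpha N]\cap\Z,\qquad Y=2P(2N)\approx N^d,\qquad\delta=(\log N)^{-2}.
\]
A quantity is \emph{tame} if it is at most $\exp((\log\log N)^{O(1)})$. The letter $M$ denotes a tame quantity that may increase from line to line. For $\lambda\in\{1,\Lambda\}$ let
\[
\mathcal A_Nf(x)=\sup_{\deg R\le s}\Bigl|\E_{n\in J}\lambda(n)e(R(n))f(x+P(n))\Bigr|.
\]

\begin{proposition}\label{p:compare}
There is a tame power of two $L$ such that, for any lengths $1\le H_Q\le N^{1/2}$ and any $1$-bounded $f$ on $\Z$,
\[
\E_{x\in[Y]}\Bigl(\mathcal A_Nf(x)-C\sum_{Q\le L}B_{Q,H_Q,Y}f(x)\Bigr)_+\lesssim\delta .
\]
\end{proposition}

We first collect the tools.

\emph{Major arcs.} A real polynomial of bounded degree is \emph{major at scale $Z$} if its coefficients satisfy $\|q\theta_j\|_{\R/\Z}\le MZ^{-j}$ for all $j\ge1$ and some $1\le q\le M$. This property is unaffected, in either direction, by substituting $a+qt$ for $t$, where $a,q$ are integers with $|a|\lesssim Z$ and $1\le q\le M$. The change of basis in \eqref{e:split} is triangular and rational. Hence, for $S$ of any bounded degree,
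\begin{equation}\label{e:majorsplit}
S\circ P+\rho\text{ is major at scale }N\iff S\text{ is major at scale }Y\text{ and }\rho\text{ is major at scale }N.
\end{equation}
By Weyl's inequality, if $e(R)$ has sum at least $N/M$ in modulus over a progression in $[2N]$, then $R$ is major at scale $N$.

\emph{The sieve.} Let $z\le(\log N)^{O(1)}$ and let $1/\eta$ be tame. Truncate inclusion--exclusion at $O(\log(1/\eta)+\log z)$ prime factors, as in Brun's pure sieve. This gives
\begin{equation}\label{e:brun}
\lambda_z(n)=\sum_{r\le M}c_r\mathbf 1_{r\mid n}+\mathrm{error},\qquad|c_r|\lesssim\log N,
\end{equation}
where the error has mean absolute value at most $\eta$, both on $[2N]$ and on $\Zh$. Consequently, for $1$-bounded $F$ of tame period and any interval $J'\subset[2N]$,
\begin{equation}\label{e:equi}
\sum_{n\in J'}\lambda_z(n)F(n)=|J'|\int_{\Zh}\lambda_zF+O(\eta N).
\end{equation}

\emph{Nilsequences.} We use the definitions of \cite[\S2]{Leng}. A nilsequence $F(g(n)\Gamma)$ is \emph{tame} if it has degree $O(1)$, dimension $(\log\log N)^{O(1)}$, and tame complexity and Lipschitz norm. Note that $M^{(\dim G)^{O(1)}}$ is then tame. We write $G_{(\ell)}$ for the lower central series.

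\begin{theorem}[{\cite[Theorem 1.2]{LSS}}]\label{t:inverse}
If $D$ is $1$-bounded and $\|D\|_{U^K[Z]}\ge1/M$, then $|\E_{[Z]}D\psi|\ge1/M'$ for a tame nilsequence $\psi$ and a tame $M'$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 4]{Leng}}]\label{t:leng}
Let $F(g(n)\Gamma)$ be tame, with $G$ of step $\ell$, and let $F$ have a nonzero $G_{(\ell)}$-frequency $\xi$ of tame size. Suppose that $N/M\le N'\le2N$ and $|\E_{n\in[N']}F(g(n)\Gamma)|\ge1/M$. Then there are at most $\dim G$ horizontal characters $\eta_i$ of tame size such that each $\eta_i\circ g$ is major at scale $N$, and $\xi$ vanishes on $G'_{(\ell)}$, where $G'=\bigcap_i\ker\eta_i$.
\end{theorem}

We also use the following standard facts with tame bounds, from \cite[Appendices A and B]{Leng}. A Lipschitz function can be uniformly approximated by a sum of tamely many vertical characters. Passing to rational subgroups and quotients preserves tameness. Finally, if the $\eta_i\circ g$ are major at scale $Y$, then $g=\epsilon g'\gamma$, where $\epsilon$ is $(M,Y)$-smooth, $g'$ is a polynomial sequence in $\bigcap\ker\eta_i$, and $\gamma$ is $M$-rational and of tame period modulo $\Gamma$.

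\begin{proof}[Proof of Proposition \ref{p:compare}]
We may assume that $f$ is supported on $[3Y]$. When applying Proposition \ref{p:pet}, we embed this interval in a cyclic group of prime order about $10Y$.

\step{1}{Replacing $\Lambda$ by the Cram\'er model.}
For all $K$ and $A$, and $2\le z\le\exp((\log N)^{1/10})$,
\begin{equation}\label{e:cramer}
\|\Lambda-\lambda_z\|_{U^K[N]}\lesssim_{K,A}(\log N)^{-A}+z^{-c_K}.
\end{equation}
For the largest $z$ this is due to Leng \cite[\S5]{Leng}, and the passage to smaller $z$ is \cite[Lemma 4.5]{KMTT}. Take $z$ to be a large power of $\log N$. Use \eqref{e:cramer} at the two endpoints of $J$, and Proposition \ref{p:pet}(a) with $\theta=(\Lambda-\lambda_z)\mathbf 1_J$. This lets us replace $\Lambda$ by $\lambda_z$ in $\mathcal A_N$, with mean error $O(\delta)$. If $\lambda=1$, take $z=1$. From now on $\lambda=\lambda_z$.

For each $x\in[Y]$ choose a phase $R_x$ attaining the supremum, and use \eqref{e:split} to write
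\[
R_x(n)=S_x(x+P(n))+\rho_x(n).
\]
In Steps 2--4 we prove the following claim. \emph{Let $E\subset[Y]$ satisfy $\sum_{x\in E}\mathcal A_Nf(x)\ge\delta Y$. Then there are $E'\subset E$ with $|E'|\ge Y/M$, a polynomial $S$ of degree at most $k$, and $\rho\in\mathcal R$ major at scale $N$, such that}
\begin{equation}\label{e:popular}
e(R_x(n))=c_x\,e\bigl(S(x+P(n))+\rho(n)\bigr)+O(\delta),\qquad x\in E',\ n\in J,\ |c_x|=1.
\end{equation}

\step{2}{Replacing $f$ by a nilsequence.}
We pass to a dual function, as in \cite{PP}. Choose $\zeta$, unimodular on $E$ and zero elsewhere, so that
\[
D(y)=\E_{n\in J}\zeta(y-P(n))\lambda(n)e(R_{y-P(n)}(n))
\]
satisfies $\sum Df\ge\delta Y$. Then $|D|\lesssim1$, $D$ is supported on $[2Y]$, and $\sum|D|^2\gtrsim\delta^2Y$. The last inequality implies $\E_{[Y]}\mathcal A_N\overline D\gtrsim\delta^2$. By Proposition \ref{p:pet}(b), $\|D\|_{U^K[2Y]}\ge(\log N)^{-O(1)}$.

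So Theorem \ref{t:inverse} gives a tame nilsequence $\psi=F(g(\cdot)\Gamma)$ with $|\sum D\psi|\ge Y/M$. Expand $D$ and use \eqref{e:brun}. We find that for at least $Y/M$ points $x\in E$ there is a progression $J_x\subset J$ with
\begin{equation}\label{e:bias}
\Bigl|\sum_{n\in J_x}e(R_x(n))\,\psi(x+P(n))\Bigr|\ge N/M.
\end{equation}

\step{3}{Lowering the step.}
Suppose that $G$ has step $\ell\ge2$. We show that \eqref{e:bias} persists, for at least $Y/M$ points, with a single tame nilsequence of smaller step. The iteration follows \cite{Leng}. The extra point is that every choice has tamely many outcomes, so by the pigeonhole principle it can be made independent of $x$.

First expand $F$ in vertical characters, so that we may assume $F$ has a frequency $\xi$. If $\xi=0$, pass to $G/G_{(\ell)}$. Otherwise choose $V\in\log G_{(\ell)}$ with $\xi(\exp V)=1$. Then
\[
e(R_x(n))\psi(x+P(n))=F(\tilde g_x(n)\Gamma),\qquad\tilde g_x(n)=\exp(R_x(n)V)\,g(x+P(n)).
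\]
If $(G_i)$ is the filtration of $G$, then $\tilde g_x$ is polynomial for the filtration $(G_{\lceil i/s\rceil})$. This has bounded degree and the same Mal'cev basis.

Apply Theorem \ref{t:leng} along $J_x$, and pigeonhole so that the $\eta_i$ do not depend on $x$. Horizontal characters vanish on $G_{(\ell)}$, so $\eta_i\circ g(x+P(\cdot))$ is major at scale $N$. By \eqref{e:majorsplit}, $\eta_i\circ g$ is major at scale $Y$. Factor $g=\epsilon g'\gamma$ accordingly.

Split $J_x$ into tamely many progressions on which $\gamma(x+P(n))\Gamma$ is constant and $\epsilon(x+P(n))$ is nearly constant. Pigeonhole the values $\gamma_0\Gamma$ and $\epsilon_0$, the latter in a net. Then \eqref{e:bias} holds with $\psi(m)$ replaced by $F(\epsilon_0g'(m)\gamma_0\Gamma)$. The function $u\mapsto F(\epsilon_0u\gamma_0\Gamma)$ on $G'$ is invariant under $G'\cap\gamma_0\Gamma\gamma_0^{-1}$, and also under $G'_{(\ell)}$, because $\xi$ vanishes there. So the new sequence is a tame nilsequence on a nilmanifold of $G'/G'_{(\ell)}$, which has step less than $\ell$.

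\step{4}{Finding a popular phase.}
After $O(1)$ repetitions $G$ is abelian. By Fourier expansion we may then take $\psi=e(-S_*)$ for a polynomial $S_*$ of bounded degree. By Weyl's inequality and \eqref{e:majorsplit}, $\rho_x$ is major at scale $N$ and $S_x-S_*$ is major at scale $Y$, for at least $Y/M$ points $x\in E$. Up to constant factors, the phases of major polynomials have a $\delta$-net of tame size on the relevant interval. One more use of the pigeonhole principle gives \eqref{e:popular}, where $(S,\rho)=(S_{x_0},\rho_{x_0})$ for any $x_0\in E'$. This proves the claim.

Apply the claim repeatedly, starting from $E=[Y]$ and removing $E'$ each time. We obtain a partition $[Y]=E_0\cup\dots\cup E_{M_0}$, with $M_0$ tame, such that $\sum_{E_0}\mathcal A_Nf\le\delta Y$ and \eqref{e:popular} holds on each of the other parts.

\step{5}{Fourier analysis for one phase.}
Fix one of these parts and its pair $(S,\rho)$. Put
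\[
f_S=e(S)f,\qquad\mu(m)=\E_{n\in J}\lambda(n)e(\rho(n))\mathbf 1_{P(n)=m}.
\]
On this part, $\mathcal A_Nf(x)\le|\sum_m\mu(m)f_S(x+m)|+O(\delta)$.

Let $\eta=\delta/M_0$. Suppose that $|\widehat\mu(\theta)|\ge\eta$. By \eqref{e:brun} and Weyl's inequality, $\rho-\theta P$ is major at scale $N$. By \eqref{e:majorsplit}, $\theta$ then lies within $L_0/Y$ of a fraction with denominator at most $L_0$, where $L_0$ is tame and the same for all parts. Choose a tame power of two $L\ge L_0/\eta$, and put
\[
Z=\lfloor Y/L\rfloor,\qquad\chi=Z^{-1}\mathbf 1_{[Z]},\qquad\mathcal D(m)=\chi(m)\sum_{q\le L}\sum_{(a,q)=1}e(am/q).
\]
Then $\widehat{\mathcal D}(\theta)=\sum_{a/q}\widehat\chi(\theta-a/q)$, and all terms but the nearest contribute $O(L^4/Z)$ in total. Thus $|\widehat{\mathcal D}|\lesssim1$ everywhere, and $\widehat{\mathcal D}=1+O(\eta)$ wherever $|\widehat\mu|\ge\eta$. By Plancherel, replacing $\mu$ by $\mu*\mathcal D$ causes a mean error $O(\eta)$ on $[Y]$. The total over all parts is $O(\delta)$.

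Write $\rho=\rho_0+\sigma$, where $\rho_0\in\mathcal R$ is rational with tame denominator and $|\sigma'|\le M/N$ on $[2N]$. We have
\[
\mu*\mathcal D(m)=\sum_{q\le L}\sum_{(a,q)=1}e(am/q)\E_{n\in J}\lambda(n)e\bigl(\rho_0(n)-aP(n)/q\bigr)e(\sigma(n))\chi(m-P(n)).
\]
This is supported on $[Y]$, and for each $m$ the variable $n$ runs over an interval. Use summation by parts and \eqref{e:equi}, with a sufficiently small error parameter. With $W_Q$ formed from $(\rho_0,z)$, we get
\[
\mu*\mathcal D(m)=\varphi(m)\sum_{Q\le L}W_Q(m)+O(\delta/Y),\qquad\varphi(m)=\E_{n\in J}e(\sigma(n))\chi(m-P(n)).
\]

The function $\varphi$ is supported on $[Y]$. Since $Z\ge N^{d-1}$, it satisfies $|\varphi|\lesssim1/Y$, and its total variation is at most $2/Z$. Replace $m$ by $m+t$, average over $t\in[H_Q]$, and then replace $\varphi(m+t)$ by $\varphi(m)$. This gives
\[
\Bigl|\sum_m\varphi(m)W_Q(m)f_S(x+m)\Bigr|\lesssim B_{Q,H_Q,Y}f(x)+Q^2H_Q/Z.
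\]
The last terms sum to $O(\delta)$ over $Q\le L$, and the proposition follows.
\end{proof}

\section{Proof of the Wiener--Wintner Theorems}

\begin{proof}[Proof of Theorem \ref{t:uniform} for polynomial phases]
We may assume $|f|\le1$. Fix $\alpha$, and let $N$ run through the integers $\lfloor\alpha^j\rfloor$. Define $\mathcal A_Nf$ on $X$ along orbits. It suffices to show that $\mathcal A_Nf\to0$ almost everywhere. Indeed, any initial interval is a union of the blocks $J$, up to a part of relative $\lambda$-mass $O(\alpha-1)+o(1)$, and we may let $\alpha\downarrow1$ along a sequence.

Put
\[
U_H(x)=\sup_{\deg S\le k}\Bigl|\E_{t\in[H]}e(S(t))f(T^tx)\Bigr| .
\]
As $f\perp\mathcal Z_k$, the uniform Wiener--Wintner Theorem \cite{Fr,EZK} says that $U_H\to0$ almost everywhere. Hence $\int U_H\,d\nu\to0$.

Fix $Q_*$ and $H$. Take $H_Q=H$ for $Q\le Q_*$, and $H_Q=Q^{C_0}$ otherwise. For large $N$ and all $Q\le L$, we have $H_Q\le N^{1/2}$ and $Y\ge Q^C$. Apply Proposition \ref{p:compare} along orbits and integrate over $X$. The errors have integrals $O(j^{-2})$, so they tend to zero almost everywhere.

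Expanding $W_Q$ into frequencies shows that $B_{Q,H,Y}f\le Q^2\E_{m\in[Y]}U_H\circ T^m$. By Birkhoff's Theorem, almost everywhere,
\[
\limsup_N\mathcal A_Nf\lesssim Q_*^2\int U_H\,d\nu+\sum_{Q>Q_*}\ \sup_{Y\ge Q^C}B_{Q,Q^{C_0},Y}f .
\]
Let $H\to\infty$. By Proposition \ref{p:max}, the remaining sum over dyadic $Q$ has $L^2$ norm $O(Q_*^{-c})$. Now let $Q_*\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:uniform} for nilsequences]
Here $P(t)=t$, so $\rho=0$, and constants may depend on $\mathcal F$. The class $\mathcal F$ is invariant under translation. We check that the preceding argument works with $\psi\in\mathcal F$ in place of $e(R)$ and $e(S)$.

Consider Lemma \ref{l:major}. Now $v_p=\lambda_{z,p}-1$, and $v_{p^j}=0$ for $j\ge2$. Thus $\|v_r\|_1\lesssim r^{\varepsilon-1}$, and the product in \eqref{e:cond} is $O(u^{\varepsilon-2})$. The large sieve argument therefore applies to every $r$ and every $1$-bounded $F$, giving $V\lesssim Q^{\varepsilon-2}$. No heavy moduli need be removed.

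We also need a net. Multiplying $g$ on the right by a $\Gamma$-valued polynomial sequence puts its Taylor coefficients in a fixed compact set. On that set, $g(t)$ is an $H^{O(1)}$-Lipschitz function of the coefficients for $t\in[H]$. So $\mathcal F$ has a $Q^{-3}$-net of size $Q^{O(1)}$ on $I$. Lemma \ref{l:major} and Proposition \ref{p:max} follow as before.

Consider Proposition \ref{p:compare}. By the converse to the inverse theorem \cite[Lemma B.5]{LSS}, a $1$-bounded $a$ satisfies
\[
\sup_{\psi\in\mathcal F}\Bigl|\E_{[N]}a\psi\Bigr|\lesssim\|a\|_{U^{k+1}[N]}^c+N^{-c}.
\]
Applying this after dividing by $C\log N$ shows that Step 1 goes through. Steps 2--5 are replaced by a direct approximation. Let $L\approx z^{5\log\log N}$. Expand the square, use \eqref{e:equi} and the fact that $\lambda_z^2$ is a multiple of $\lambda_z$, and then apply Parseval's identity and Rankin's trick:
\[
\E_J\Bigl|\lambda_z-\sum_{Q\le L}W_Q\Bigr|^2\le O(\delta^2)+\sum_{\substack{q>L\\q\mid\prod_{p\le z}p}}\ \prod_{p\mid q}\frac1{p-1}\lesssim\delta^2.
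\]
The last paragraph of Step 5 then applies with $\varphi=\mathbf 1_J/|J|$.

Finally, define $U_H$ as a supremum over the sequences $\psi(t)e(\theta t)$, with $\psi\in\mathcal F$ and $\theta\in\R$. These come from one smooth function on $G/\Gamma\times\mathbb T$, so $U_H\to0$ almost everywhere by \cite{EZK}. The proof concludes as before.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:nil}]
By Weierstrass approximation it suffices to treat the weights $e(R)$ in Theorem \ref{t:main}. There are countably many polynomials $P$, so we fix $P$ and $k$ and take $\deg R\le s$. Likewise, there are countably many rationally filtered, connected and simply connected nilmanifolds, and every nilsequence is realized on one of them. So in Theorem \ref{t:nil} we may fix the class $\mathcal F$.

The maximal functions along $P(n)$ and $P(p_n)$ are bounded on $L^p$ for $p>1$ \cite{B,Nair}, and the weights are uniformly bounded. Hence the set of $f$ for which the conclusion holds is a closed subspace of $L^p$, and we may assume that $f$ is bounded.

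Passing to the process $(f(T^nx))_{n\in\Z}$, we may take $X$ to be a compact shift space. The set of sequences for which the conclusion holds is coanalytic, and so universally measurable. By the ergodic decomposition we may therefore assume that $T$ is ergodic.

Write $f=f_1+f_2$ with $f_1=\E(f\mid\mathcal Z_k)$. For $f_2$, the averages tend to zero by Theorem \ref{t:uniform}. Here we use that, by the Prime Number Theorem, the $\Lambda$-weighted average of a bounded sequence differs from its average over the primes by $o(1)$.

By \cite{HK1}, $f_1$ is an $L^2$ limit of continuous functions $h$ on nilsystem factors. For such $h$ and every point $x$ of the nilsystem, the product of $h(T^{P(n)}x)$ with the weight is a nilsequence. Its averages converge along the integers \cite{Lei} and along the primes \cite{GT,Eis}. By the closure property above, the conclusion holds for $f_1$ as well.
\end{proof}

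\appendix
\section{Correlations of the Local Densities}

Here we prove the estimate used in Lemma \ref{l:corr}. Absolute values of elements of $\overline{\Q}_p$ are $p$-adic, and constants are uniform in $p$.

Let $F\ne0$ be a polynomial over $\Q_p$ of degree at most $D$, and let $\|F\|$ be the size of its largest coefficient. Then
\begin{equation}\label{e:sublevel}
\operatorname{meas}\{m\in\Z_p:|F(m)|\le\epsilon\|F\|\}\le D\epsilon^{1/D}.
\end{equation}
Indeed, for $m\in\Z_p$ the ratio $|F(m)|/\|F\|$ is the product of $|m-\theta|$ over the roots $\theta$ with $|\theta|\le1$.

\begin{lemma}
Let $j\ge1$, and let $u=u_i$ and $u'=u'_{i'}$ be given by \eqref{e:u} for the pairs $(\rho,z)$ and $(\rho',z')$. With suprema over these pairs and over rational $S$ of degree at most $k$,
\begin{gather}
\int_{\Z_p}\sup\Bigl|\int_{\Z_p}\Pi_ju(m)\overline{\Pi_ju'(m+h)}e_p(S(m))\,dm\Bigr|\,dh\lesssim p^{C(i+i')-cj},\label{e:local}\\
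\sup\Bigl|\int_{\Z_p}\Pi_ju(m)e_p(S(m))\,dm\Bigr|\lesssim p^{Ci-cj}.\label{e:local2}
\end{gather}
\end{lemma}

\begin{proof}
The second bound follows from the first on squaring the integral and writing the two variables as $m$ and $m+h$. For the first, we begin without the projections. For $h\in\Z_p$ put
\[
\mathcal I(h)=\int_{\Z_p}u(m)\overline{u'(m+h)}e_p(S(m))\,dm,\qquad|\mathcal I(h)|\lesssim p^{i+i'}.
\]
This is an integral over the curve $P(n)=m$, $P(n')=m+h$. Its phase $\rho(n)-\rho'(n')+S(m)$ equals $S(0)$ plus a combination of the monomials
\[
m^l\quad(1\le l\le k),\qquad m^ln^a,\ \ m^ln'^a\quad(0\le l\le k,\ 1\le a<d).
\]
Let $p^B$ be the maximum of $1$ and the sizes of the coefficients. Then $B$ does not depend on $h$, and it is unchanged when $S$ is translated by an element of $\Z_p$. Also, the coordinates of $\rho$ have size at most $p^B$. We claim that for a fixed nonzero $\Theta\in\Z[h]$,
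\begin{equation}\label{e:curve}
|\mathcal I(h)-\mathbf 1_{B=0}\,e_p(S(0))|\lesssim p^{C(i+i')}\,|\Theta(h)|^{-1}p^{-c\max(B,1)}.
\end{equation}

\emph{The generic curve.} Let $h$ be an indeterminate, and work over $\overline{\Q(h)}$. The covers $m=P(n)$ and $m=P(n')-h$ have disjoint sets of finite branch points. The affine line has no nontrivial connected unramified cover, so their Galois closures are linearly disjoint; compare \cite{GK}. Hence the curve is irreducible. Its coordinate ring is free over the polynomials in $m$, with basis $n^an'^{a'}$, $0\le a,a'<d$.

Let $\Phi_{\mathbf c}$ be the combination of the monomials above with coefficient vector $\mathbf c$. Put
\[
\Psi_{\mathbf c}=P'(n)P'(n')\,\frac{d\Phi_{\mathbf c}}{dm},
\]
a polynomial in $m,n,n'$, and let $\mathcal N_{\mathbf c}(m)\in\Q[h,\mathbf c][m]$ be its norm. If $\mathbf c\ne0$, then $\Phi_{\mathbf c}$ is nonconstant on the curve, so $\mathcal N_{\mathbf c}\ne0$. By the Nullstellensatz, a power of each coordinate of $\mathbf c$ lies in the ideal of $\Q(h)[\mathbf c]$ generated by the coefficients of $\mathcal N_{\mathbf c}$. Clearing denominators gives a nonzero $\Theta\in\Z[h]$ such that
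\begin{equation}\label{e:norm}
\|\mathcal N_{\mathbf c}\|\ge|\Theta(h)|\qquad\text{whenever }h\in\Z_p\text{ and }\max_\iota|\mathbf c_\iota|=1 .
\end{equation}
By the Bertini--Noether theorem we may enlarge $\Theta$ so that $p\nmid\Theta(h)$ forces $p$ to be large and the curve to be absolutely irreducible modulo $p$.

\emph{The case $B\le1$.} If $i+i'\ge1$ or $p\mid\Theta(h)$, then \eqref{e:curve} follows from the trivial bound. Otherwise, by Hensel's lemma, $\mathcal I(h)$ equals $p^{-1}(1+O(p^{-1}))$ times a sum over all but $O(1)$ of the $\mathbb F_p$-points of the curve. If $B=0$, the summand is constant, and there are $p+O(\sqrt p)$ points by Weil's theorem. If $B=1$, the summand is an additive character of a nonconstant function of bounded degree. The sum is then $O(\sqrt p)$ by Bombieri's theorem \cite{Bom}.

\emph{The case $B\ge2$.} Write the phase as $S(0)+p^{-B}\Phi_{\mathbf c}$ with $\max|\mathbf c_\iota|=1$. Put $i_*=\max(i,i')$ and $t=\lceil B/2\rceil+2i_*$. On each coset of $p^t\Z_p$, Hensel's lemma organizes the roots $n,n'$ occurring in $u,u'$ into $O(1)$ branches. The weights $\lambda$ are constant on each branch. For $y\in p^t\Z_p$,
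\[
n(m+y)\equiv n(m)+y/P'(n(m))\pmod{p^{2t-3i}\Z_p},
\]
and similarly for $n'$. So $\Phi_{\mathbf c}(m+y)\equiv\Phi_{\mathbf c}(m)+y\,\Phi_{\mathbf c}'(m)$ modulo $p^B$.

A branch therefore integrates to zero unless $|\Phi_{\mathbf c}'|\le p^{t-B}$ throughout its coset. In that case $|\mathcal N_{\mathbf c}(m)|\lesssim p^{2i_*-\lfloor B/2\rfloor}$ on the coset, since the other conjugates of $\Psi_{\mathbf c}$ have size $O(1)$. By \eqref{e:sublevel} and \eqref{e:norm}, the set of such $m$ has measure
\[
\lesssim\bigl(p^{2i_*-\lfloor B/2\rfloor}/|\Theta(h)|\bigr)^c .
\]
This proves \eqref{e:curve}.

\emph{The projections.} If $i\ge j/4$, then \eqref{e:local} is trivial, so assume $i<j/4$. By Hensel's lemma, $u$ is invariant under $p^t\Z_p$ for $t=\max(2i+1,B+i)$. Thus if $j\ge2$, either $\Pi_ju=0$ or $B>3j/4$. So in all cases we may assume that $\max(B,1)\ge3j/4$.

We have $\Pi_ju=u*\vartheta$, where $\vartheta$ is the difference of the Haar probability measures on $p^j\Z_p$ and $p^{j-1}\Z_p$. The inner integral in \eqref{e:local} is therefore
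\[
\iint\mathcal I_a(h+a-a')\,d\vartheta(a)\,d\vartheta(a'),
\]
where $\mathcal I_a$ is formed with $S(\cdot+a)$. If $B=0$, then $e_p(S(a))$ is constant, and this term disappears because $\vartheta$ has total mass zero. By \eqref{e:curve} and the trivial bound, the supremum in \eqref{e:local} is
\[
\lesssim p^{C(i+i')}\iint\min\bigl(1,|\Theta(h+a-a')|^{-1}p^{-cj}\bigr)\,d|\vartheta|(a)\,d|\vartheta|(a').
\]
Integrate in $h$, and apply \eqref{e:sublevel} to the set where $|\Theta|\le p^{-cj/2}$.
\end{proof}

\end{document}
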